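# Stretched Filtrations and Growth of Pointed Hopf Algebras, with Applications to Noetherianity and Gelfand–Kirillov Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every affine pointed Hopf algebra degenerates, through a suitably weighted filtration, to one generated by grouplike and skew primitive elements. When the Gelfand–Kirillov dimension is finite, the degeneration preserves the growth. We then prove that a pre-Nichols algebra of diagonal type and polynomial growth has finitely many PBW generators. It follows that, in characteristic zero, a pointed Hopf algebra of finite Gelfand–Kirillov dimension whose group is abelian or torsion-free has integral dimension, and is Noetherian if it is affine. This answers the Noetherianity question of Brown and Gilmartin, and the integrality question, for these algebras, which include all pointed Hopf domains. The same conclusions hold over $p$-groups and for connected Hopf algebras over any field.

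*Key words:* pointed Hopf algebra; skew primitive; filtration; Gelfand–Kirillov dimension; Noetherian algebra; Nichols algebra; Lyndon word

*2020 Mathematics Subject Classification:* 16T05; 16P90; 16P40; 17B37

## 1 Introduction

By the theorems of Gromov [14] and Bass [8], a finitely generated group of polynomial growth is virtually nilpotent and has an integral degree of growth. Its group algebra is then Noetherian. Finitely generated algebras in general share neither property. Brown and Gilmartin [9] asked whether an affine Hopf algebra of finite Gelfand–Kirillov dimension is Noetherian. A companion problem is whether the dimension of a Hopf algebra, when finite, is an integer, see [9, 28].

Zhuang [28] proved both statements for connected Hopf algebras in characteristic zero. He also computed the dimension of a pointed Hopf algebra under the assumption that its coradically graded algebra is affine. Andruskiewitsch, Heckenberger and Vendramin [2] recently conjectured that a post-Nichols algebra over a polycyclic-by-finite group is Noetherian exactly when it is affine of finite dimension in this sense. They proved this for Nichols algebras of diagonal type. For those algebras, Angiono and García Iglesias [7] had shown that polynomial growth forces a finite root system, as conjectured in [1]. Pre-Nichols algebras of polynomial growth have been classified for many diagonal braidings, with Cartan types $A$ and $D$ at $q=-1$ among the cases left aside [3, 6]. In the opposite direction, Noetherian pointed Hopf algebras are affine [17].

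The difficulty in going further is that the coradical filtration can destroy both finite generation and growth, see Section 2.2. So we ask:

> Is there a filtration which starts at the grouplikes, simplifies the coproduct, and still remembers the growth and the ideals of the algebra?

Our answer is related to the work of Kaufmann and Mo [18]. They showed that the construction of antipodes does not depend on one particular filtration. Any filtration starting at the grouplikes, along which the coproduct descends, will serve, and the coalgebra can be organized by *colors*, that is, by pairs of grouplikes. In Section 3 we spread the layers of a generating subcoalgebra so far apart that every generator becomes skew primitive, and we use the colors to count dimensions. The result holds over any field and for any group.

**Theorem 3.5.** *Let $H$ be an affine pointed Hopf algebra with $\operatorname{GKdim}H<\infty$. There is a pre-Nichols algebra $R$ of a finite-dimensional Yetter–Drinfeld module such that the growth of $H$ is the product of the growths of $R$ and of $G(H)$, and $H$ is Noetherian if $R$ is.*

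Section 4 treats diagonal braidings. We compare two product formulas for the Hilbert series. The comparison shows that almost all PBW generators are odd and braid trivially with everything. A parity argument then shows that they cannot be both infinite in number and sparse.

**Theorem 4.3.** *In characteristic zero, an $\mathbb N^\theta$-graded pre-Nichols algebra of diagonal type and polynomial growth has finitely many PBW generators. It is Noetherian and its degree of growth is an integer.*

Section 5 degenerates other braidings to diagonal ones, and Section 6 assembles the main result. The *link group* of $H$ is the subgroup of $G(H)$ generated by the degrees of the nontrivial skew primitives.

**Theorem 6.1.** *Let $H$ be a pointed Hopf algebra over $k$ with $\operatorname{GKdim}H<\infty$. Assume one of the following:*

*(a) $\operatorname{char}k=0$ and the link group is abelian;*

*(b) $\operatorname{char}k=0$ and $G(H)$ is torsion-free;*

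*(c) the link group is a $p$-group and $\operatorname{char}k\in\{0,p\}$.*

*Then $\operatorname{GKdim}H$ is an integer. If $H$ is affine, then it is Noetherian and its growth is bounded above and below by positive multiples of $n^{\operatorname{GKdim}H}$.*

Nothing is assumed about generation in degree one, about semisimplicity of the braiding, or about the coradically graded algebra. One implication of the conjecture of [2] follows for abelian and for torsion-free groups. We do not treat arbitrary link groups, and we make no claim about Hopf algebras that are not pointed.

Several ingredients have precedents. Weighted generators and Lyndon words are used for connected and pointed Hopf algebras in [17, 27], and growth is bounded below by counting skew primitives in [26]. Degenerations to Nichols algebras are studied in [22]. Reduction modulo $p$ followed by the augmentation filtration comes from [16]. That an infinite-dimensional finitely generated Lie algebra has an enveloping algebra of superpolynomial growth goes back to [25]. The results we quote on Lyndon words and root systems are stated in Appendix A.

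## 2 Pointed Hopf algebras and their links

### 2.1 Setup and basic notation

We refer to [4, 23] for Hopf algebras and to [20] for growth. We work over a field $k$. *Affine* means finitely generated as an algebra, and *Noetherian* means left and right Noetherian. We write $f\asymp g$ if $f/g$ is bounded above and below by positive constants.

A Yetter–Drinfeld module over a group $\Gamma$ is a $k\Gamma$-module $V=\bigoplus_g V_g$ with $h\cdot V_g=V_{hgh^{-1}}$. Its *support* is $\{g: V_g\ne0\}$. Its braiding is $c(v\otimes w)=g\cdot w\otimes v$ for $v\in V_g$.

A *pre-Nichols algebra* of $V$ is a graded Hopf algebra quotient $R=T(V)/I$ in Yetter–Drinfeld modules, with $V$ primitive and $I\subset T^{\ge2}(V)$. The smallest one is the Nichols algebra $\mathcal B(V)$, whose relations are the kernels of the quantum symmetrizers. We may always replace $\Gamma$ by the subgroup generated by the support, since this does not change the braiding.

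For a graded algebra $R$ put $\rho_R(n)=\dim R_{\le n}$.

**Definition 2.1.** A connected graded algebra $R$ has *property (N)* if it is Noetherian and $\rho_R(n)\asymp n^e$ for an integer $e\ge0$.

Let $H$ be a pointed Hopf algebra and $G=G(H)$. The *link group* $N\subset G$ is generated by those $g$ for which some $x\notin kG$ satisfies $\Delta x=x\otimes1+g\otimes x$. We use three standard facts.

* **(F1)** If $C,D\subset H$ are subcoalgebras, then $G(CD)=G(C)G(D)$ [23, Chapter 5].
* **(F2)** A pointed bialgebra is a Hopf algebra if and only if its grouplikes form a group. This is a consequence of Takeuchi's lemma, see [18] and [23, Section 5.2].
* **(F3)** $H=\bigoplus_{aN\in G/N}H_{aN}$ as a coalgebra, with $G(H_{aN})=aN$ [24].

**Lemma 2.2.** *$H$ is the directed union of its affine Hopf subalgebras.*

*Proof.* A finite subset lies in a finite-dimensional subcoalgebra. Add $1$ and the inverses of its grouplikes, and take the subalgebra generated. This is a pointed bialgebra whose grouplikes form a group by (F1). It is a Hopf subalgebra by (F2). ∎

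### 2.2 Key examples

Write $\operatorname{gr}_cH$ for the graded algebra of the coradical filtration.

**Example 2.3.** Let $\operatorname{char}k=p$ and $H=k[x]$ with $x$ primitive. All the $x^{p^i}$ are primitive, and $\operatorname{gr}_cH=k[x_0,x_1,\dots]/(x_i^p)$. This algebra has Gelfand–Kirillov dimension $0$ and is not Noetherian.

**Example 2.4.** Let $\operatorname{char}k=0$. Let $L$ be the Lie superalgebra with an even basis element $x$, odd basis elements $y_0,y_1,\dots$, and nonzero brackets $[x,y_i]=y_{i+1}$. Then $H=U(L)\#kC_2$ is affine, and $\operatorname{gr}_cH$ has dimension $1$. But $\operatorname{GKdim}H=\infty$, because the $\binom nr$ increasing products of $r$ elements among $y_1,\dots,y_n$ are linearly independent.

Thus odd generators that braid trivially do not contribute to the Gelfand–Kirillov dimension of $\operatorname{gr}_cH$. They will turn out to be the only obstacle in the diagonal case.

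## 3 Stretched filtrations

In this section $k$ is arbitrary and $H$ is affine and pointed. Fix a finite-dimensional subcoalgebra $C$ that generates $H$. We enlarge it so that $\Sigma=G(C)$ contains $1$ and is closed under inversion. By (F1), $G(C^n)=\Sigma^n$, and $\Sigma$ generates $G$.

### 3.1 The filtration and its colors

Let $C_0\subset\dots\subset C_m=C$ be the coradical filtration of $C$. For $i\ge1$,
$$\Delta(C_i)\subset C_0\otimes C_i+C_i\otimes C_0+C_{i-1}\otimes C_{i-1}.\tag{3.1}$$
This is a descent condition of the kind used in [18]. Set $w_0=0$ and $w_i=3^{i-1}$ for $i\geq1$, so that $2w_{i-1}<w_i$.

**Definition 3.1.** The *stretched filtration* of $H$ is
$$F_n=\sum_{w_{i_1}+\dots+w_{i_r}\le n}C_{i_1}\cdots C_{i_r}.$$

It is exhaustive and multiplicative, and $F_0=kG$. By (3.1) and multiplicativity of $\Delta$, we have $\Delta F_n\subset\sum_aF_a\otimes F_{n-a}$. Hence $B=\operatorname{gr}_FH$ is a graded bialgebra with $B_0=kG$. It is pointed, so it is a Hopf algebra by (F2).

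Let $\pi\colon B\to kG$ be the projection. Then $B=Q\#kG$, where
$$Q=\{b:(\mathrm{id}\otimes\pi)\Delta b=b\otimes1\}$$
is a connected graded Hopf algebra in Yetter–Drinfeld modules over $G$. We call the degree in $B$ the *weight*.

**Proposition 3.2.** *The algebra $Q$ is generated by a Yetter–Drinfeld submodule $V$ of primitive elements. This submodule is graded by positive weights, is finitely generated over $kG$, and has support in $N$.*

*Proof.* For $i\ge1$ let $U_i$ be the image of $C_i$ in $B_{w_i}$. The $U_i$ and $kG$ generate $B$. Since $2w_{i-1}<w_i$, the last term of (3.1) disappears in $B$:
$$\Delta(U_i)\subset kG\otimes U_i+U_i\otimes kG.$$
The two components make $U_i$ a $kG$-bicomodule. So $U_i$ is the direct sum of its color components, indexed by pairs $(g,h)$. On such a component, $\Delta u=u\otimes h+g\otimes u$. Then $uh^{-1}$ is a primitive element of $Q$ of $G$-degree $gh^{-1}$.

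Let $U$ be the finite-dimensional span of these elements $uh^{-1}$, and let $V=kG\cdot U$, where $G$ acts by conjugation. Then $B=k\langle V\rangle\,kG$, so $Q=k\langle V\rangle$.

Each $F_n$ is a subcoalgebra, so it splits along (F3). Therefore $B=\bigoplus B_{aN}$ as a graded coalgebra, with $B_{aN}\cap kG=k[aN]$. Let $0\ne v\in V_g$. The right coaction $v\mapsto v\otimes1$ puts $v$ in $B_N$, and the left coaction $v\mapsto g\otimes v$ puts it in $B_{gN}$. Hence $g\in N$. ∎

### 3.2 Counting primitives

**Lemma 3.3.** *Let $x_1,\dots,x_n$ be linearly independent, $\Gamma$-homogeneous primitive elements of a Hopf algebra in Yetter–Drinfeld modules over a group $\Gamma$. For each $r$, the products $x_{i_1}\cdots x_{i_r}$ with $i_1<\dots<i_r$ are linearly independent.*

*Proof.* Let $P$ be the space of primitives. The iterated reduced coproduct sends a product of $r$ primitives to the quantum symmetrizer of their tensor product. So it suffices to prove the claim in $\mathcal B(P)$.

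If $x_j$ has degree $g_j$, then $\mathcal B(P)$ has a skew derivation $\partial_j$ with
$$\partial_j(x_i)=\delta_{ij},\qquad \partial_j(ab)=a\,\partial_j(b)+\partial_j(a)\,(g_j\cdot b).$$
Given a nontrivial linear relation, let $j$ be the largest index occurring in it. This index occurs only in the last position. So $\partial_j$ deletes the last letter of the products containing $x_j$ and kills the other products. This gives a nontrivial relation of length $r-1$, and we conclude by induction. ∎

**Proposition 3.4.** *If $\operatorname{GKdim}H<\infty$, then $\dim V<\infty$.*

*Proof.* Let $V(n)$ be the span of $\Sigma^n\cdot U$. It is a $G$-graded subspace of $(k\Sigma+U)^{2n+1}$. If $V(n)=V(n+1)$, then $V(n)=V$. So if $V$ is infinite-dimensional, then $\dim V(n)\ge n$ for all $n$. Lemma 3.3 then gives
$$\dim(k\Sigma+U)^{r(2n+1)}\ge\binom nr.$$
Thus $\operatorname{GKdim}B\ge r$ for every $r$. But $\operatorname{GKdim}B\le\operatorname{GKdim}H$ by [20, Lemma 6.5]. ∎

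### 3.3 Reduction to pre-Nichols algebras

**Theorem 3.5.** *Suppose $\operatorname{GKdim}H<\infty$. There are a finite-dimensional Yetter–Drinfeld module $V$ over $G$ with support in $N$, a pre-Nichols algebra $R$ of $V$, and an integer $\kappa\geq1$, such that for all $n\ge 1$*
$$\dim C^n\le\rho_R(\kappa n)\,|\Sigma^n|,\qquad \rho_R(n)\,|\Sigma^n|\le\dim C^{\kappa n}.\tag{3.2}$$
*If $R$ has property (N), then $H$ is Noetherian and $\dim C^n\asymp n^d$ for an integer $d$.*

*Proof.* Take $V$ and $Q$ as above. The spaces $(k+V)^n$ form a Hopf filtration of $Q$ by Yetter–Drinfeld submodules. The associated graded algebra $R$ is a pre-Nichols algebra of $V$, and $\rho_R(n)=\dim(k+V)^n$.

For the first inequality, let $D\subset B$ be the associated graded space of $C^n$ for the filtration $C^n\cap F_j$. It is a graded subcoalgebra, concentrated in weights at most $w_mn$, and $D_0=k\Sigma^n$. Thus
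$$(\mathrm{id}\otimes\pi)\Delta(D)\subset D\otimes k\Sigma^n.$$
On $Qg$ this coaction is $b\mapsto b\otimes g$. Hence $D\subset\bigoplus_{g\in\Sigma^n}Qg$. Since $V$ has positive weights, the elements of $Q$ of weight at most $w_mn$ lie in $(k+V)^{w_mn}$. Therefore $\dim C^n=\dim D\le\rho_R(w_mn)|\Sigma^n|$.

For the second inequality, lift a weight-homogeneous basis of $V$ to $H$. The lifts lie in some $C^s$. The subspace $(k+V)^n\Sigma^n$ of $B$ has dimension $\rho_R(n)|\Sigma^n|$. It has a basis of products of basis elements of $V$ and elements of $\Sigma$. The corresponding products in $H$ are linearly independent and lie in $C^{(s+1)n}$. This proves (3.2).

The group $G$ has polynomial growth. So it is virtually nilpotent [14], and $|\Sigma^n|\asymp n^{d(G)}$ for an integer $d(G)$ [8]. If $\rho_R(n)\asymp n^e$, then (3.2) gives $\dim C^n\asymp n^{e+d(G)}$.

If $R$ is Noetherian, so is $Q$. Then $B=Q\#kG$ is Noetherian because $G$ is polycyclic-by-finite [21, Theorem 1.5.12]. Hence $H$ is Noetherian. ∎

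## 4 Pre-Nichols algebras of diagonal type

In this section $k$ has characteristic zero. We may assume it is algebraically closed, since extending scalars preserves Hilbert series and hard words, and Noetherianity descends.

Fix a bicharacter $q\colon\mathbb Z^\theta\times\mathbb Z^\theta\to k^\times$, and let $\alpha_1,\dots,\alpha_\theta$ be the standard basis. Graded spaces are braided by $v\otimes w\mapsto q(\deg v,\deg w)\,w\otimes v$. Let $R$ be an $\mathbb N^\theta$-graded pre-Nichols algebra on generators $x_i$ of degree $\alpha_i$, with Hilbert series $h_R=\sum_\gamma\dim R_\gamma\,t^\gamma$.

### 4.1 Two product formulas

For $0\ne\gamma\in\mathbb N^\theta$, let $N_\gamma$ be the order of $q(\gamma,\gamma)$ if this is a root of unity different from $1$. Otherwise let $N_\gamma=\infty$. Put
$$f_\gamma=\sum_{0\le j<N_\gamma}t^{j\gamma}=1+t^\gamma+\cdots.$$
By induction on the total degree, there are unique integers $m_R(\gamma)$ with
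$$h_R=\prod_\gamma f_\gamma^{\,m_R(\gamma)}.$$

The first formula for these exponents comes from the PBW basis of Theorem A.1. A hard word of degree $\gamma$ and height $N_\gamma$ contributes $f_\gamma$. Any other hard word of degree $\gamma$ has infinite height, with $N_\gamma<\infty$. It contributes $(1-t^\gamma)^{-1}=f_\gamma f_{N_\gamma\gamma}$, because $q(N_\gamma\gamma,N_\gamma\gamma)=1$. Consequently
$$\#\{\text{hard words of degree }\gamma\}\le m_R(\gamma).\tag{4.1}$$

The second formula comes from a Nichols algebra, possibly of infinite rank.

**Lemma 4.1.** *There is a space $P$, graded by $\mathbb N^\theta\setminus\{0\}$ with finite-dimensional components, such that $h_R=h_{\mathcal B(P)}$. Moreover $\dim P_{\alpha_i}=1$ for all $i$.*

*Proof.* Let $A$ be a connected $\mathbb N^\theta$-graded braided Hopf algebra with $h_A=h_R$. Write $\mathsf P(A)$ for its primitives and $\mathsf Q(A)=A^+/(A^+)^2$.

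Let $A'$ be the graded Hopf algebra of the filtration by powers of $A^+$. Let $A''$ be the graded Hopf algebra of the coradical filtration of $A'$. Both inherit the $\mathbb N^\theta$-grading and have Hilbert series $h_R$.

The first layer $\mathsf Q(A)$ of $A'$ is primitive. The primitives of $A''$ are exactly its first layer $\mathsf P(A')$, and they inject into $\mathsf Q(A'')$. So for every $\gamma$,
$$\dim\mathsf Q(A)_\gamma\le\dim\mathsf P(A'')_\gamma\le\dim\mathsf Q(A'')_\gamma\le\dim R_\gamma.$$

Put $A^{(0)}=R$ and $A^{(j+1)}=(A^{(j)})''$. For each $\gamma$, the dimensions of $\mathsf P(A^{(j)})_\gamma$ and $\mathsf Q(A^{(j)})_\gamma$ stabilize to a common value. Let $P_\gamma$ have this dimension.

Fix $n$ and take $j$ large. Then $\mathsf P(A^{(j)})\to\mathsf Q(A^{(j)})$ is bijective in total degrees at most $n$. So in these degrees $A^{(j)}$ equals the subalgebra generated by its primitives. Since $A^{(j)}$ is coradically graded, that subalgebra is $\mathcal B(\mathsf P(A^{(j)}))$. The braiding is determined by the degrees, so this algebra has the same Hilbert series as $\mathcal B(P)$ up to degree $n$. The last assertion follows from $\dim R_{\alpha_i}=1$. ∎

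### 4.2 Transparent degrees

Put $\tilde q(\beta,\gamma)=q(\beta,\gamma)q(\gamma,\beta)$. Call $\beta$ *transparent* if $\tilde q(\beta,\gamma)=1$ for all $\gamma$. The transparent degrees form a subgroup of $\mathbb Z^\theta$. On it, $\beta\mapsto q(\beta,\beta)$ is a homomorphism to $\{\pm1\}$. We call a transparent degree *even* or *odd* accordingly.

**Proposition 4.2.** *If $\rho_R$ is polynomially bounded, then all but finitely many hard words of $R$ have odd transparent degree.*

*Proof.* Choose a homogeneous basis of the space $P$ of Lemma 4.1, and call its elements vertices. Join two distinct vertices of degrees $\beta,\gamma$ when $\tilde q(\beta,\gamma)\ne1$.

Any finite set of vertices generates a Nichols subalgebra of $\mathcal B(P)$. This subalgebra has polynomial growth, because $h_{\mathcal B(P)}=h_R$. By Theorem A.2, every vertex therefore has finitely many neighbors.

A vertex whose degree $\beta$ is not transparent satisfies $\tilde q(\beta,\alpha_i)\ne1$ for some $i$. So it is the vertex of degree $\alpha_i$ or one of its neighbors. Hence there are only finitely many such vertices.

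The vertices of transparent degree are isolated. The Hilbert series of a Nichols algebra is multiplicative over the components of its diagram [13]. An even transparent vertex contributes $(1-t^\beta)^{-1}$, so polynomial growth allows only finitely many of them. An odd one contributes $1+t^\beta=f_\beta$.

Let $P'$ be the span of the vertices that are not odd transparent. We have shown that $P'$ is finite-dimensional and
$$h_R=h_{\mathcal B(P')}\prod_{v\text{ odd transparent}}f_{\deg v}.$$
By Theorem A.2, $\mathcal B(P')$ has finitely many hard words in its own generators. As in Section 4.1, $h_{\mathcal B(P')}$ is then a finite product of series $f_\gamma$. By uniqueness of the exponents, $m_R(\gamma)=0$ for all but finitely many $\gamma$ that are not odd transparent. Now apply (4.1). ∎

### 4.3 Finiteness of the PBW basis

**Theorem 4.3.** *If $\rho_R$ is polynomially bounded, then $R$ has finitely many hard words and has property (N).*

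*Proof.* By Proposition 4.2 there is an $\ell\ge1$ such that every hard word of length greater than $\ell$ has odd transparent degree.

Let $u$ be hard with $|u|>2\ell$, and let $u=vw$ be its standard factorization. Both factors are hard by Theorem A.1(2). One of them has length greater than $\ell$, so its degree is odd transparent, as is the degree of $u$. The degree of the other factor is the difference of these two degrees, so it is *even* transparent. That factor therefore has length at most $\ell$. We conclude:

> every hard word of length $n>2\ell$ has a hard factor with length in $[n-\ell,\,n-1]$.

Suppose there are infinitely many hard words. Their lengths are then unbounded. Descending from an arbitrarily long one, we meet every interval of $\ell$ consecutive integers above $2\ell$. So there are distinct hard words $v_1,v_2,\dots$ and a constant $a$ with $|v_j|\le aj$.

All heights are at least $2$. Hence the $2^j$ square-free ordered monomials in $[v_1],\dots,[v_j]$ are linearly independent, and $\rho_R(aj^2)\ge2^j$. This contradicts polynomial growth.

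Let $u_1<\dots<u_r$ be the hard words. The PBW basis gives $\rho_R(n)\asymp n^e$, where $e$ is the number of hard words of infinite height.

It remains to prove that $R$ is Noetherian. Let $R^{(i)}$ be the subalgebra generated by $[u_i],\dots,[u_r]$, so that $R^{(1)}=R$, and put $R^{(r+1)}=k$.

We claim that $R^{(i+1)}$ contains $[w]$ for every Lyndon word $w>u_i$. This is clear if $w$ is hard. Otherwise $[w]$ is a combination of products of super-letters greater than $w$. Each factor is either shorter than $w$, or of the same length and greater. The claim follows by induction on the length and, for fixed length, by descending induction on the word.

By the claim and Theorem A.1(1),
$$[u_i]\,b-q(\deg u_i,\deg b)\,b\,[u_i]\in R^{(i+1)}$$
for $b=[u_j]$ with $j>i$. By the twisted Leibniz rule, this holds for every homogeneous $b\in R^{(i+1)}$. Thus
$$R^{(i+1)}+[u_i]R^{(i+1)}=R^{(i+1)}+R^{(i+1)}[u_i].$$
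By the Hilbert basis theorem in the form [21, Theorem 1.2.10], $R^{(i)}$ is Noetherian if $R^{(i+1)}$ is. Descending induction finishes the proof. ∎

For the trivial braiding no classification is needed, and the characteristic is irrelevant.

**Proposition 4.4.** *Over any field, a pre-Nichols algebra $R$ of a finite-dimensional space $V$ braided by the flip has property (N) if $\rho_R$ is polynomially bounded.*

*Proof.* The graded Lie subalgebra $L\subset R$ generated by $V$ consists of primitives, and $L_{n+1}=[V,L_n]$. If $L$ is infinite-dimensional, then $L_n\ne0$ for all $n\geq1$. Lemma 3.3 then gives $\rho_R(rn)\ge\binom nr$ for every $r$, a contradiction.

So $R$ is a quotient of $U(L)$ with $\dim L<\infty$. Filtering by powers of $k+L$ yields an affine commutative graded algebra. Hence $R$ is Noetherian, and its growth is governed by a Hilbert polynomial. ∎

## 5 Degenerating the braiding

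### 5.1 Leading forms

Let $R$ and $R'$ be connected graded algebras with finite-dimensional components, possibly over different fields. Call $R'$ a *degeneration* of $R$ if $\rho_R=\rho_{R'}$ and the following holds on each side: there is an inclusion-preserving map from the graded one-sided ideals of $R$ to those of $R'$ which preserves Hilbert series.

Such a map preserves strict inclusions. An $\mathbb N$-graded algebra is Noetherian once its graded one-sided ideals satisfy the ascending chain condition. So *property (N) passes from $R'$ to $R$*.

**Lemma 5.1.** *Let $R$ be a pre-Nichols algebra of $V$. Suppose $V$ has a basis $x_1,\dots,x_\theta$, with weights $\lambda_i$ in a totally ordered abelian group, such that*
$$c(x_i\otimes x_j)\in q_{ij}\,x_j\otimes x_i+\operatorname{span}\{x_a\otimes x_b:\lambda_a+\lambda_b<\lambda_i+\lambda_j\}\tag{5.1}$$
*with $q_{ij}\in k^\times$. Then $R$ degenerates to an $\mathbb N^\theta$-graded pre-Nichols algebra with diagonal braiding $(q_{ij})$.*

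*Proof.* Order $\mathbb N^\theta$ first by total degree, then by $\sum n_i\lambda_i$, and then lexicographically. This total order is compatible with addition.

Write $R=T/I$, where $T$ is the tensor algebra. For a graded subspace $J\subset T$, let $J'$ be the span of the leading multihomogeneous components of its elements. This operation preserves inclusions, Hilbert series and one-sided ideals. So $R'=T/I'$ is a degeneration of $R$.

Let $\Delta'$ be the coproduct of $T$ for the diagonal braiding. Both coproducts are built from the respective braidings acting on adjacent letters. By (5.1), if $f$ has leading form $f'$, then $\Delta f$ has leading form $\Delta'f'$ for the total multidegree on $T\otimes T$.

Choose a basis of $T$ that contains a basis of $I$ and has linearly independent leading forms. Its tensor square shows that the leading forms of $I\otimes T+T\otimes I$ span $I'\otimes T+T\otimes I'$. Hence $I'$ is a coideal for $\Delta'$. It is $\mathbb N^\theta$-graded and lies in $T^{\ge2}$, as required. ∎

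### 5.2 Commuting supports

**Proposition 5.2.** *Let $\operatorname{char}k=0$, and let $V$ be a finite-dimensional Yetter–Drinfeld module over an abelian group $A$. A pre-Nichols algebra $R$ of $V$ with polynomial growth has property (N).*

*Proof.* We may assume $k$ is algebraically closed. The group $A$ preserves each $V_g$, and can be triangularized on it. So there is a basis $x_j\in V_{g_j}$, and there are characters $\chi_j$, with
$$a\cdot x_j\in\chi_j(a)x_j+\operatorname{span}\{x_i:i<j\}.$$
Then (5.1) holds with $\lambda_j=j$ and $q_{ij}=\chi_j(g_i)$. Apply Lemma 5.1 and Theorem 4.3. ∎

### 5.3 Supports in a $p$-group

**Lemma 5.3.** *Let $\operatorname{char}k=p$, and let $V$ be a finite-dimensional Yetter–Drinfeld module over a finite $p$-group $A$. Then $V$ has a weighted basis satisfying (5.1) with all $q_{ij}=1$.*

*Proof.* The augmentation ideal $J$ of $kA$ is nilpotent, and its powers form a Hopf filtration. The Yetter–Drinfeld condition
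$$\delta(h\cdot v)=h_{(1)}v_{(-1)}S(h_{(3)})\otimes h_{(2)}\cdot v_{(0)}$$
gives $\delta(J^aV)\subset\sum_{s=0}^aJ^s\otimes J^{a-s}V$. Hence $W=\bigoplus_aJ^aV/J^{a+1}V$ is a graded Yetter–Drinfeld module over the connected graded cocommutative Hopf algebra $K=\bigoplus_sJ^s/J^{s+1}$. The braiding of $V$ preserves the filtration of $V\otimes V$ and induces the braiding of $W$.

The dual $K^*$ acts on $W$ by $f\cdot w=f(w_{(-1)})w_{(0)}$. The ideal $\mathfrak n=\{f:f(1)=0\}$ lowers degrees, so it acts nilpotently. Cocommutativity gives
$$h\cdot(f\cdot w)=\big(f\circ\operatorname{ad}S(h_{(1)})\big)\cdot(h_{(2)}\cdot w).$$
The coadjoint action preserves $\mathfrak n$, so each $\mathfrak n^bW$ is stable under $K$.

Take a homogeneous basis $e_0=1,e_1,\dots$ of $K$. Its dual basis has $e^0=\varepsilon$ and $e^s\in\mathfrak n$ for $s\ge1$. The braiding of $W$ is
$$c(w\otimes w')=w'\otimes w+\sum_{s\ge1}e_s\cdot w'\otimes e^s\cdot w.$$
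Every term of the sum has strictly larger total $\mathfrak n$-adic depth than $w\otimes w'$.

Choose a homogeneous basis of $W$ adapted to the chain $\mathfrak n^bW$, and lift it to $V$. Give a basis vector of degree $a$ and depth $b$ the weight $(-a,-b)$ in the lexicographically ordered group $\mathbb Z^2$. Then (5.1) holds. ∎

**Proposition 5.4.** *Let $\operatorname{char}k\in\{0,p\}$, and let $V$ be a finite-dimensional Yetter–Drinfeld module over a finite $p$-group $A$. A pre-Nichols algebra $R$ of $V$ with polynomial growth has property (N).*

*Proof.* In characteristic $p$, combine Lemmas 5.3 and 5.1 with Proposition 4.4.

In characteristic zero, choose a valuation ring $\mathcal O$ of $k$ whose residue field $\mathbb F$ has characteristic $p$. Let $V_{\mathcal O}$ be the $\mathcal O$-span of the $A$-orbit of a homogeneous basis of $V$. Let $R_{\mathcal O}$ be the $\mathcal O$-subalgebra of $R$ that it generates.

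Finitely generated torsion-free $\mathcal O$-modules are free, so each $(R_{\mathcal O})_n$ is free of rank $\dim R_n$. The braiding preserves $V_{\mathcal O}\otimes V_{\mathcal O}$, so the coproduct restricts to $R_{\mathcal O}$. Therefore $\bar R=R_{\mathcal O}\otimes\mathbb F$ is a pre-Nichols algebra over $\mathbb FA$, with $\rho_{\bar R}=\rho_R$.

Let $J$ be a graded one-sided ideal of $R$. The quotient of $(R_{\mathcal O})_n$ by $J\cap(R_{\mathcal O})_n$ is finitely generated and torsion-free, hence free. So $(J\cap R_{\mathcal O})\otimes\mathbb F$ is a one-sided ideal of $\bar R$ with the same Hilbert series as $J$. Thus $\bar R$ is a degeneration of $R$, and the first case applies. ∎

## 6 Application to pointed Hopf algebras

**Theorem 6.1.** *Let $H$ be a pointed Hopf algebra with $\operatorname{GKdim}H<\infty$, satisfying one of the following:*

*(a) $\operatorname{char}k=0$ and the link group is abelian;*

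*(b) $\operatorname{char}k=0$ and $G(H)$ is torsion-free;*

*(c) the link group is a $p$-group and $\operatorname{char}k\in\{0,p\}$.*

*Then $\operatorname{GKdim}H$ is an integer. If $H$ is affine, then it is Noetherian, and $\dim C^n\asymp n^{\operatorname{GKdim}H}$ for every finite-dimensional generating subspace $C\ni1$.*

*Proof.* Suppose first that $H$ is affine. Take $V$ and $R$ from Theorem 3.5. By (3.2), $R$ has polynomial growth. Let $A\subset N$ be the subgroup generated by the support of $V$. This support is finite and stable under conjugation.

In case (a), $A$ is abelian.

In case (b), $A$ permutes its finite generating set by conjugation, so its center has finite index. By Schur's theorem $[A,A]$ is finite, and hence trivial. So $A$ is abelian again.

In case (c), $A$ is a finitely generated torsion subgroup of the virtually nilpotent group $G(H)$. So it is a finite $p$-group.

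By Proposition 5.2 or 5.4, $R$ has property (N). Theorem 3.5 gives the assertions for one generating subspace, and hence for all of them.

In general, each of the three hypotheses passes to Hopf subalgebras. By Lemma 2.2, $\operatorname{GKdim}H$ is the supremum of a bounded set of integers. ∎

**Corollary 6.2.** *The conclusions of Theorem 6.1 hold for the following Hopf algebras of finite Gelfand–Kirillov dimension:*

1. *pointed Hopf algebras with abelian group, in characteristic zero;*
2. *pointed Hopf algebras that are domains, in characteristic zero;*
3. *connected Hopf algebras, over any field.*

*Proof.* The first class satisfies (a). The grouplikes of a domain form a torsion-free group, so the second satisfies (b). The third has trivial link group, so it satisfies (a) or (c). ∎

Together with the theorem of Jia and Zhang [17], this shows that being affine and being Noetherian are equivalent for these algebras.

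The next statement contains the implication "affine of finite Gelfand–Kirillov dimension implies Noetherian" of the conjecture in [2], for abelian and for torsion-free groups.

**Corollary 6.3.** *Let $\operatorname{char}k=0$ and let $\Gamma$ be abelian or torsion-free. Let $E$ be a connected graded Hopf algebra in Yetter–Drinfeld modules over $\Gamma$, for instance a post-Nichols algebra. If $E$ is affine and $\operatorname{GKdim}E<\infty$, then $E$ is Noetherian and $\operatorname{GKdim}E$ is an integer.*

*Proof.* Choose $s$ so that $W=E_{\le s}$ generates $E$. Then $W$ is a finite-dimensional Yetter–Drinfeld submodule. As in the proof of Theorem 6.1, its support generates a finitely generated abelian group $A$, and $E$ is supported in $A$.

Let $\Sigma\ni1$ be a finite symmetric generating set of $A$. In $H=E\#kA$ we have
$$(W+k\Sigma)^n\subset W^n\Sigma^n\subset(W+k\Sigma)^{2n}.$$
So $H$ is affine and pointed, with $\operatorname{GKdim}H=\operatorname{GKdim}E+\operatorname{rank}A$. Theorem 6.1(a) applies to $H$. Since $H$ is free over $E$ on both sides, $E$ is Noetherian as well. ∎

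## 7 Conclusion and outlook

### 7.1 Conclusion

Stretching the filtration that starts at the grouplikes reduces both questions, for every pointed Hopf algebra, to pre-Nichols algebras of finite-dimensional Yetter–Drinfeld modules. We have answered them when the support commutes, in characteristic zero, and when it generates a $p$-group, in characteristic $0$ or $p$.

For affine $H$ with commuting support, the proof also identifies the dimension. It is the degree of growth of $G(H)$ plus the number of PBW generators of infinite height in the diagonal degeneration.

### 7.2 Outlook

Three problems are not settled here.

The first concerns arbitrary link groups. By Theorem 3.5, it would suffice to prove property (N) for every pre-Nichols algebra of polynomial growth of a finite-dimensional Yetter–Drinfeld module.

The second concerns abelian groups in positive characteristic. Our proof for them uses Theorem A.2, which we have only in characteristic zero. Case (c) does not use it.

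The third is the converse implication of the conjecture in [2], that Noetherian post-Nichols algebras have polynomial growth. Degeneration alone does not give this, since Noetherianity need not pass to a degeneration.

## Appendix A. Lyndon words and root systems

Let $k$ be algebraically closed of characteristic zero, and let $R$ be as in Section 4. Order the words in $x_1<\dots<x_\theta$ lexicographically, with a proper prefix smaller than the whole word.

A word is *Lyndon* if it is smaller than all its proper suffixes. A Lyndon word $u$ of length at least $2$ has a *standard factorization* $u=vw$, where $w$ is its longest proper Lyndon suffix. The word $v$ is then Lyndon too. The *super-letters* are defined by
$$[x_i]=x_i,\qquad [u]=[v][w]-q(\deg v,\deg w)[w][v].$$
A Lyndon word $u$ is *hard* if, in $R$, the element $[u]$ is not a linear combination of products, of total degree $\deg u$, of super-letters $[w]$ with $w>u$.

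The following theorem is due to Kharchenko [19]. We use the ordering and bracket conventions of [5, Section 2].

**Theorem A.1.**

1. *For Lyndon words $u<v$, the element $[u][v]-q(\deg u,\deg v)[v][u]$ is a linear combination of products of super-letters $[w]$ with $w>u$.*
2. *A Lyndon word is hard if and only if it is not, in $R$, a linear combination of greater words of the same degree. In particular, Lyndon subwords of hard words are hard.*
3. *Each hard word $u$ has a height $h(u)\in\{N_{\deg u},\infty\}$ such that the monomials $[u_1]^{n_1}\cdots[u_r]^{n_r}$, with $r\ge0$, hard words $u_1>\dots>u_r$, and $0<n_i<h(u_i)$, form a basis of $R$.*

The degrees of the hard words of a Nichols algebra are its positive roots. Its *diagram* has the generators as vertices, and two of them are joined when $\tilde q\ne1$ on their degrees.

**Theorem A.2.** *Let $V$ be finite-dimensional and of diagonal type, with $\operatorname{GKdim}\mathcal B(V)<\infty$. Then $\mathcal B(V)$ has finitely many hard words. Moreover, the number of neighbors of a vertex in its diagram is bounded by an absolute constant.*

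The first assertion is the main theorem of Angiono and García Iglesias [7]. The second then follows from Heckenberger's classification [15]. Apart from diagrams of bounded rank, the connected diagrams with a finite root system form finitely many series, each of bounded valence.
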